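\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{a4wide}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Tgn}{\mathcal T_{g,n}}
\newcommand{\Mgn}{\mathcal M_{g,n}}
\newcommand{\Sgn}{\Sigma_{g,n}}
\newcommand{\MF}{\mathcal{MF}}
\newcommand{\Ff}{\mathcal F}
\newcommand{\Ww}{\mathcal W}
\newcommand{\Yy}{\mathcal Y}
\newcommand{\dT}{d_{\mathrm{Teich}}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\mult}{mult}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
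\numberwithin{equation}{section}

\title[Critical exponents and totally geodesic subvarieties of $\Mgn$]{Critical exponents of monodromy groups and totally geodesic subvarieties of the Moduli Space of Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the monodromy group of any $k$-dimensional subvariety of the moduli space $\Mgn$ has critical exponent at least $2k$ for the Teichm\"uller metric, and that equality holds exactly when the subvariety is totally geodesic. Total geodesy is therefore detected by the dimension and the group alone. As consequences, a totally geodesic subvariety is determined by its monodromy among all subvarieties of the same dimension, and Teichm\"uller curves, as well as covering constructions of dimension at least three, are characterized by the growth of their monodromy groups.
\end{abstract}
\maketitle

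\section{Introduction}

Fix $g,n$ with $3g-3+n>0$, and write $\pi:\Tgn\to\Mgn=\Tgn/\PMod(\Sgn)$ for the quotient map from Teichm\"uller space to moduli space. By a \emph{subvariety} $N\subset\Mgn$ we mean a closed irreducible algebraic subvariety. A \emph{lift} of $N$ is an irreducible component $M$ of $\pi^{-1}(N)$. Its stabilizer $\Gamma_M<\PMod(\Sgn)$ is the \emph{monodromy group} of $N$, and is well defined up to conjugacy.

A closed complex submanifold of $\Tgn$ is called \emph{Teichm\"uller} if it is totally geodesic for the Teichm\"uller metric $\dT$, that is, if it contains the Teichm\"uller disk through any two of its points. A subvariety is called \emph{Teichm\"uller} if its lifts are.

Serv\'an~\cite{Servan} showed that a subvariety which is totally geodesic for the Weil--Petersson metric can be recovered from its monodromy group, and deduced that it is locally rigid. In that theorem total geodesy is the hypothesis. Here we start from an \emph{arbitrary} subvariety and ask what the group knows about it. The relevant invariant turns out to be the \emph{critical exponent} of a subgroup $\Gamma<\PMod(\Sgn)$,
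\[
\delta(\Gamma)=\limsup_{R\to\infty}\frac1R\log\#\{\gamma\in\Gamma:\dT(X,\gamma X)\le R\}.
\]
It does not depend on $X\in\Tgn$ and is unchanged by passing to a subgroup of finite index. We use the normalization $\dT=\frac12\log K$, in which Teichm\"uller disks have curvature $-4$.

\begin{theorem}[\textbf{Entropy rigidity}]\label{theo:main}
Let $N\subset\Mgn$ be a subvariety of dimension $k\ge1$, with lift $M$. Then
\[
\delta(\Gamma_M)\ge 2k,
\]
and equality holds if and only if $N$ is a Teichm\"uller subvariety.
\end{theorem}

The subvariety may be singular, and nothing is assumed about the way it meets the boundary of $\Mgn$. In terms of families of curves the theorem reads as follows.

\begin{corollary}[\textbf{Number of moduli}]\label{cor:families}
Let $\phi:B\to\Mgn$ classify a non-isotrivial algebraic family of curves over a smooth connected quasi-projective variety, and let $G$ be its monodromy group. Then $\dim\phi(B)\le\delta(G)/2$. Equality holds if and only if the closure of $\phi(B)$ is a Teichm\"uller subvariety.
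\end{corollary}

\noindent\textbf{Examples: the case of equality.} For $N=\Mgn$ the value $\delta=6g-6+2n$ agrees with the lattice point count of Athreya--Bufetov--Eskin--Mirzakhani~\cite{ABEM}. For a Teichm\"uller curve, $\Gamma_M$ acts as a lattice on a Teichm\"uller disk and $\delta=2$. Other Teichm\"uller subvarieties are the \emph{covering constructions}, obtained by pulling back complex structures under a branched cover and forgetting only ramification points~\cite{BS,MMW}, and the surfaces found in~\cite{MMW,EMMW}.

\begin{remark}[\textbf{Earlier work}]
Theorem~\ref{theo:main} belongs to the line of rigidity theorems of Bowen~\cite{Bowen} and Besson--Courtois--Gallot~\cite{BCG}. For compact subvarieties of complex hyperbolic manifolds, the inequality $\delta\ge2k$ was conjectured by Dey--Kapovich~\cite{DK} and proved by Connell--McReynolds--Wang~\cite{CMW}. In complex hyperbolic space all Busemann functions have the same Levi form. This fails for the Teichm\"uller metric, which is neither Riemannian nor negatively curved. Moreover, the extremal subvarieties of $\Mgn$ are never compact, so the cusps cannot be avoided.

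For a curve in $\Mgn$ with faithful monodromy, the inequality $\delta\ge2$ follows from the Schwarz lemma. The known characterizations of Teichm\"uller curves among all algebraic curves are Hodge theoretic; see M\"oller~\cite{Moller} and Hu--Zuo~\cite{HZ}. We know of no earlier characterization of total geodesy in $\Mgn$ by the growth of the monodromy group, even for $k=1$.
\end{remark}

Theorem~\ref{theo:main} has the following applications.

\medskip\noindent\textbf{Application 1. Recognizing covering constructions.}
Jia~\cite{Jia} proved that every Teichm\"uller submanifold of dimension at least $3$ is a covering construction. Combining this with Theorem~\ref{theo:main}, the growth of the monodromy group forces the existence of a branched cover.

\begin{corollary}\label{cor:covering}
Let $N\subset\Mgn$ be a subvariety of dimension $k$, with lift $M$.
\begin{enumerate}
\item If $k=1$, then $N$ is a Teichm\"uller curve if and only if $\delta(\Gamma_M)\le2$.
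\item If $k\ge3$, then $N$ is given by a covering construction if and only if $\delta(\Gamma_M)\le2k$.
\end{enumerate}
\end{corollary}

\noindent\textbf{Application 2. Global rigidity.}
Since total geodesy is a property of the group, it passes to any family of the same dimension with the same monodromy.

\begin{corollary}[\textbf{Global rigidity}]\label{cor:rigidity}
Let $M\subset\Tgn$ be a Teichm\"uller submanifold of dimension $k\ge1$. Let $\phi:B\to\Mgn$ be as in Corollary~\ref{cor:families}, with monodromy group contained in $\Gamma_M$. Then $\dim\phi(B)\le k$. If equality holds, then $M$ is a lift of the closure of $\phi(B)$.
\end{corollary}

For instance, a Veech group which is not a lattice does not contain the monodromy group of any non-isotrivial algebraic family. Corollary~\ref{cor:rigidity} also implies that all Teichm\"uller subvarieties are locally rigid in the sense of~\cite{Servan} (Remark~\ref{rmk:local}). Rigidity was proved for Teichm\"uller curves by McMullen~\cite{McM-rigid}, and for totally marked and regular covering constructions by Serv\'an~\cite{Servan}. The general case was raised by Arana-Herrera--Wright~\cite[Question 10.6]{AW}.

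\medskip\noindent\textbf{Application 3. Lower bounds on growth.}
The theorem can also be read as a statement about subgroups of mapping class groups.

\begin{corollary}\label{cor:growth}
\mbox{}
\begin{enumerate}
\item The monodromy group of a complete subvariety of dimension $k\ge1$ has critical exponent greater than $2k$. In particular, the monodromy group of a Kodaira fibration has critical exponent greater than $2$.
\item For $g\ge2$ and $n\ge1$, the pure surface braid group $\ker(\PMod(\Sgn)\to\Mod(\Sigma_g))$ has critical exponent greater than $2n$.
\end{enumerate}
\end{corollary}

Our proof gives no effective lower bound for $\delta(\Gamma_M)-2k$, which leaves the following open.

\begin{question}
Is there $\varepsilon=\varepsilon(g,n)>0$ such that every $k$-dimensional subvariety of $\Mgn$ with $\delta(\Gamma_M)<2k+\varepsilon$ is Teichm\"uller?
\end{question}

\noindent\textbf{Paper overview.}
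Section~\ref{section:prelim} lists the results that we quote, and constructs a function $y$ measuring depth in the cusps. In Section~\ref{section:ext} we replace $e^{2\dT(X_0,\cdot)}$ by a sum $E$ of two extremal length functions. The function $-1/E$ is plurisubharmonic, and a limit of its normalized translates can have degenerate Levi form on an open subset of $M$ only if $M$ is tangent to a family of Teichm\"uller disks. In Section~\ref{section:inequality} we apply Stokes' theorem on $M$ to $E^{-p}(dd^c\log E)^{k-1}$ with $p>\delta/2$. The $dd^c$ of this form has a sign when $p\le k$. The main difficulty is that its mass may escape into the cusps, and we control this with a Hardy inequality. This yields $\delta\ge2k$, and in the case of equality it produces a degenerate limit. In Section~\ref{section:rigidity} we use the theorems of Eskin--Mirzakhani--Mohammadi and Filip to pass from that one family of disks to total geodesy. Section~\ref{section:converse} contains the converse and the corollaries.

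\section{Teichm\"uller geometry and the cusps of a subvariety}\label{section:prelim}

We write $d^c=\frac i2(\bar\partial-\partial)$, so that $dd^cu=i\partial\bar\partial u$ and $du\wedge d^cu=i\partial u\wedge\bar\partial u$. The letters $C$ and $c$ denote positive constants whose values may change from line to line.

\subsection{Extremal length}
The cotangent space of $\Tgn$ at $X$ is the space $Q(X)$ of integrable holomorphic quadratic differentials, and the Teichm\"uller norm $\|\mu\|$ is dual to $\|q\|_1=\int_X|q|$. Let $\MF$ be the space of measured foliations. For $\xi\in\MF$ and $X\in\Tgn$ there is a unique $q_\xi(X)\in Q(X)$ whose horizontal foliation, with transverse measure $|\operatorname{Im}\sqrt q|$, represents $\xi$. It depends continuously on $(X,\xi)$~\cite{HM}. The \emph{extremal length} is $\Ext_\xi(X)=\|q_\xi(X)\|_1$. We will use the formulas of Kerckhoff~\cite{Kerckhoff} and Gardiner~\cite{Gardiner} and the inequality of Minsky~\cite{Minsky}:
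\begin{equation}\label{eq:classical}
e^{2\dT(X,Y)}=\max_{\xi\ne0}\frac{\Ext_\xi(Y)}{\Ext_\xi(X)},\qquad
\partial\Ext_\xi(\mu)=\pm\int_X\mu\,q_\xi(X),\qquad
i(\xi,\xi')^2\le\Ext_\xi\Ext_{\xi'}.
\end{equation}
The sign is a fixed convention and will not matter.

\subsection{Strata}
The nonzero quadratic differentials over $\Tgn$ are partitioned into finitely many locally closed \emph{strata}, according to their orders at the zeros and marked points. Let $\hat X\to X$ be the (possibly disconnected) double cover on which $q=\zeta^2$, and let $\hat\Sigma$ be the preimage of the zeros and marked points. The class of $\zeta$ in the anti-invariant cohomology $H^1_-(\hat X,\hat\Sigma;\CC)$ gives holomorphic \emph{period coordinates} on the stratum. The group $\GL_2^+(\RR)$ acts linearly in these coordinates, and its orbits project to Teichm\"uller disks.

We record one standard computation.
\begin{equation}\label{eq:vertical}
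\parbox{0.86\textwidth}{A tangent vector to a stratum which projects to zero in $\Tgn$ is an element $\varphi\in Q(X)$. In period coordinates it is the class of $\varphi/2\zeta$, which is a \emph{holomorphic} $1$-form on $\hat X$.}
\end{equation}
Indeed, $\varphi/2\zeta$ is the derivative of $\sqrt q$. If $q$ has order $m\ge1$ at an unmarked point, then $\varphi$ has order at least $m-1$ there. If $q$ has order $m\ge-1$ at a marked point, then $\varphi$ has order at least $m$. In both cases $\varphi/\zeta=O(|z|^{-1/2})\,dz$ in a coordinate on $X$, so it is holomorphic on $\hat X$.

An \emph{affine invariant submanifold} is a connected, properly immersed submanifold of a stratum over $\Mgn$, given locally in period coordinates by subspaces $V\otimes\CC$ with $V$ real. We need the following facts. They are stated for abelian differentials in the references, and apply to our strata by passing to branched covers, as in~\cite{Wright-TG}.
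\begin{enumerate}
\item[(A1)] A closed $\GL_2^+(\RR)$-invariant subset of a stratum over $\Mgn$ is a finite union of affine invariant submanifolds~\cite{EMM}.
\item[(A2)] Affine invariant submanifolds are algebraic~\cite{Filip}.
\item[(A3)] Periodic orbits of the Teichm\"uller flow are dense in every affine invariant submanifold~\cite{Wright-field}.
\end{enumerate}

\subsection{The cusps}
McMullen~\cite{McM-Kahler} constructed a $\PMod(\Sgn)$-invariant K\"ahler form $\omega$ on $\Tgn$ whose norm is comparable to the Teichm\"uller norm, and such that
\[
\omega=d\beta\quad\text{for a bounded real $1$-form $\beta$ on $\Tgn$.}
\]
Norms of differential forms are always taken with respect to $\omega$.

Fix a subvariety $N$ of dimension $k\ge1$, a lift $M$, and a smooth point $X_0\in M$. Let $\Gamma<\Gamma_M$ be the intersection of $\Gamma_M$ with the level $3$ subgroup. It has finite index and acts freely on $\Tgn$. Put $\delta=\delta(\Gamma)=\delta(\Gamma_M)$. Integrals over $M$ are taken over its smooth locus. Since integration over an analytic set is a closed current, Stokes' theorem holds on $M$ for compactly supported smooth forms on $\Tgn$.

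\begin{lemma}[\textbf{Height function}]\label{lemma:height}
There is a smooth $\PMod(\Sgn)$-invariant function $y:\Tgn\to[1,\infty)$ with the following properties.
\begin{enumerate}
\item $|dy|\le Cy$ and $|dd^cy|\le C$.
\item $|d(y|_M)|\ge cy$ at every smooth point of $M$ where $y$ is sufficiently large.
\item $M/\Gamma$ has finite volume, and every $X\in M$ is within distance $C\log y(X)+C$ of the orbit $\Gamma X_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s$ be the canonical section of the orbifold line bundle associated with the boundary of the Deligne--Mumford compactification. Choose a smooth hermitian metric with $\|s\|^2\le e^{-1}$, and set $y=-\log\|s\|^2$. In plumbing coordinates $(t_i,z_j)$, in which the boundary is $\prod t_i=0$, we have $y=-\sum\log|t_i|^2$ up to a smooth function. The covectors $dt_i/t_i$ and $dz_j$ are quadratic differentials with $L^1$-norms $O(\log(1/|t_i|))$ and $O(1)$ respectively (\cite{Masur-WP}; see also~\cite{LSY}). This gives (1).

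The normalization of $M/\Gamma$ is quasi-projective and finite over $N$~\cite[Section 3]{Servan}. By stable reduction and resolution of singularities, there are a connected smooth projective variety $\bar B$, a normal crossing divisor $D$, and a proper generically finite surjection $\bar B\setminus D\to M/\Gamma$, such that the induced family extends to a family of stable curves whose singular fibers are exactly those over $D$. Cover $\bar B$ by finitely many sets $\{\max|w_i|<\frac12\}$, where $(w_1,\dots,w_k)$ is a chart onto the unit polydisk in which $D=\{w_1\cdots w_r=0\}$. In such a chart
\[
y=-\sum_{i\le r}m_i\log|w_i|^2+(\text{a smooth function}),\qquad m_i\ge1 .
\]
The Teichm\"uller metric is the Kobayashi metric~\cite{Royden}. So the vectors $v_i=w_i\log(1/|w_i|)\,\partial_{w_i}$ for $i\le r$, and $\partial_{w_i}$ for $i>r$, have images of bounded norm.

If $y$ is large, then $\log(1/|w_i|)\ge cy$ for some $i\le r$, and $|\partial y(v_i)|\ge cy$. This gives (2). The same bound on norms shows that the volume is finite. It also shows that moving $w_1,\dots,w_r$ radially to modulus $\frac12$ traces a path of length at most $C\log y+C$, which ends in a fixed compact subset of $\bar B\setminus D$. This gives (3).
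\end{proof}

\section{Extremal length along a submanifold}\label{section:ext}

The Levi form of extremal length was studied by Liu--Su~\cite{LS} and by Miyachi~\cite{Miyachi-ext}, who showed that $-1/\Ext_\xi$ is plurisubharmonic. We need to know exactly when this Levi form degenerates along a submanifold, on which $q_\xi$ may have multiple zeros everywhere. We therefore give the computation.

\begin{definition}
Let $U\subset\Tgn$ be a locally closed complex submanifold. A nonzero $\xi\in\MF$ is \emph{tame} on $U$ if $q_\xi(U)$ lies in a single stratum.
\end{definition}

Since $q_\xi$ is continuous and the strata are finitely many locally closed sets, every nonempty $U$ has a nonempty open subset on which $\xi$ is tame.

\begin{lemma}\label{lemma:tame}
Let $\xi$ be tame on $U$. Locally, $q_\xi(U)$ lies in a submanifold $\Ww$ of the stratum obtained by fixing the imaginary parts of all period coordinates. The projection $\Ww\to\Tgn$ is an immersion, and $q_\xi:U\to\Ww$ is a real-analytic embedding.
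\end{lemma}

\begin{proof}
Locally in the stratum, the holonomies of the edges of a triangulation by saddle connections determine the period coordinates. Consider the $\RR$-tree dual to the lift of $\xi$ to the universal cover of the punctured surface. It depends only on $\xi$ and has countably many branch points, and the zeros and marked points of $q_\xi(X)$ project to branch points. Up to sign, the imaginary part of the holonomy of a saddle connection is the distance between the projections of its endpoints. It is thus a continuous function of $X$ with countably many values, so it is locally constant.

By \eqref{eq:vertical}, a tangent vector to $\Ww$ which projects to zero is the class of a holomorphic $1$-form with real periods, so it vanishes. Hence $\Ww\to\Tgn$ is a real-analytic immersion. The map $q_\xi$ is a continuous section of it over $U$, and the last claim follows.
\end{proof}

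\begin{lemma}[\textbf{Levi form}]\label{lemma:levi}
Let $\xi$ be tame on $U$, put $F=\Ext_\xi|_U$, and let $0\ne\mu\in T_XU$. Then
\[
0<\partial\bar\partial F(\mu,\bar\mu)\le2\|\mu\|^2F
\qquad\text{and}\qquad
2|\partial F(\mu)|^2\le F\,\partial\bar\partial F(\mu,\bar\mu).
\]
If the last inequality is an equality, then $\mu$ is tangent to the Teichm\"uller disk of $q_\xi(X)$.
\end{lemma}

\begin{proof}
Restrict to a holomorphic disk in $U$ with coordinate $z$ and $\partial_z=\mu$ at $X$. Write $q=q_\xi=\zeta^2$ and $[\zeta]=A+iB$, with $A,B\in H^1_-(\hat X,\hat\Sigma;\RR)$. By Lemma~\ref{lemma:tame}, $B$ is constant. The underlying surface depends holomorphically on $z$, so $\varphi=\partial_{\bar z}q$ is a tangent vector to the stratum which projects to zero. Put $\eta=\varphi/2\zeta$. Since $A$ is real, \eqref{eq:vertical} gives the following identities in \emph{relative} cohomology:
\begin{equation}\label{eq:derivatives}
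\partial_{\bar z}[\zeta]=\partial_{\bar z}A=[\eta],\qquad \partial_z[\zeta]=\partial_zA=[\bar\eta].
\end{equation}
The tangent vector $\partial_zq$ projects to $\mu$. Therefore $\eta\ne0$. Moreover, if $\eta$ is a multiple of $\zeta$, then $\partial_z[\zeta]$ is a multiple of $[\bar\zeta]$. In that case $\partial_zq$ is tangent to the $\GL_2^+(\RR)$-orbit, and $\mu$ is tangent to the Teichm\"uller disk of $q$.

Put $\langle u,v\rangle=\frac12\int_{\hat X}u\wedge v$ and $h(u,v)=\frac i2\langle u,\bar v\rangle$. The form $h$ is positive definite on holomorphic $1$-forms, and $F=h(\zeta,\zeta)=\langle A,B\rangle$. As $\eta$ and $\zeta$ are holomorphic, $\langle\eta,\zeta\rangle=0$. Hence
\[
\partial_{\bar z}F=\langle\eta,B\rangle=h(\eta,\zeta).
\]
Applying $\partial_z$ to the identity $\langle\partial_{\bar z}A,\zeta\rangle=0$ and using \eqref{eq:derivatives} gives $\langle\partial_z\partial_{\bar z}A,\zeta\rangle=-\langle\eta,\bar\eta\rangle=2i\,h(\eta,\eta)$. The class $\partial_z\partial_{\bar z}A$ is real, so taking imaginary parts yields
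\[
\partial_z\partial_{\bar z}F=2h(\eta,\eta)>0.
\]
The last inequality of the lemma is now the Cauchy--Schwarz inequality for $h$, and equality forces $\eta$ to be a multiple of $\zeta$.

Finally, applying $\partial_{\bar z}$ to Gardiner's formula gives
\[
2h(\eta,\eta)=\Big|\int_X\mu\varphi\Big|\le\|\mu\|\,\|\varphi\|_1\le2\|\mu\|\sqrt{h(\eta,\eta)F},
\]
so $h(\eta,\eta)\le\|\mu\|^2F$.
\end{proof}

\begin{corollary}\label{cor:sums}
Let $F=\Ext_{\xi_1}+\Ext_{\xi_2}$, where $\xi_1\neq0$ and each nonzero $\xi_j$ is tame on $U$. Then on $U$
\[
0<dd^c\log F\le C\omega\qquad\text{and}\qquad dd^c(-1/F)\ge0.
\]
If $dd^c(-1/F)$ is degenerate on $T_XU$, then the Teichm\"uller disk of $q_{\xi_1}(X)$ is tangent to $U$ at $X$.
\end{corollary}

\begin{proof}
Let $F_j$ be the nonzero summands. Evaluating on a nonzero tangent vector to $U$,
\[
2|\partial F|^2\le2F\sum_j\frac{|\partial F_j|^2}{F_j}\le F\,\partial\bar\partial F,
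\]
and if the two ends are equal then equality holds in Lemma~\ref{lemma:levi} for each $F_j$. The claims follow from $\partial\bar\partial(-1/F)=F^{-3}(F\partial\bar\partial F-2|\partial F|^2)$ and $\partial\bar\partial\log F=F^{-2}(F\partial\bar\partial F-|\partial F|^2)$.
\end{proof}

\noindent\textbf{A smooth substitute for the distance.}
Let $\lambda_1,\lambda_2$ be the horizontal and vertical foliations of a differential in the open stratum which has no horizontal or vertical saddle connection. These foliations admit no Whitehead move, so they are tame on all of $\Tgn$. Define
\[
E=\Ext_{\lambda_1}+\Ext_{\lambda_2},\qquad b=\log E.
\]
These are smooth functions. By Kerckhoff's formula $b$ is $2$-Lipschitz, and in fact
\begin{equation}\label{eq:distance}
b(X)=2\dT(X_0,X)+O(1).
\end{equation}
To see the lower bound, choose $\xi$ with $\Ext_\xi(X_0)=1$ and $\Ext_\xi(X)=e^{-2\dT(X_0,X)}$. Since $\lambda_1$ and $\lambda_2$ fill, compactness gives $i(\lambda_1,\xi)+i(\lambda_2,\xi)\ge c$, and Minsky's inequality applies.

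We will work with the three $(1,1)$-forms
\[
\alpha=dd^cb,\qquad\sigma=db\wedge d^cb,\qquad\rho=\alpha-\sigma=E\,dd^c(-1/E).
\]
By Corollary~\ref{cor:sums},
\begin{equation}\label{eq:positivity}
0<\alpha\le C\omega,\qquad 0\le\sigma\le\alpha,\qquad\rho\ge0 .
\end{equation}
Since $\sigma\wedge\sigma=0$, we have $\alpha^k=\rho^k+k\,\sigma\wedge\alpha^{k-1}$. Together with $dd^ce^{-pb}=pe^{-pb}(p\sigma-\alpha)$, this gives the identity on which the proof rests:
\begin{equation}\label{eq:identity}
dd^c(e^{-pb})\wedge\alpha^{k-1}=-p\,e^{-pb}\big(\rho^k+(k-p)\,\sigma\wedge\alpha^{k-1}\big).
\end{equation}

\noindent\textbf{Limits of translates.}
For $\gamma\in\PMod(\Sgn)$ put $E_\gamma(X)=E(\gamma X)/E(\gamma X_0)$. Let $\Ff$ be the closure of the set of all $E_\gamma$ under locally uniform convergence. Each $E_\gamma$ has the form $\Ext_{\xi_1}+\Ext_{\xi_2}$ with value $1$ at $X_0$, and such pairs $(\xi_1,\xi_2)$ form a compact set. Hence $\Ff$ is compact and all its elements have this form. For $F\in\Ff$, the functions $\log F$ and $-1/F$ are continuous and plurisubharmonic, being limits of such functions. Monge--Amp\`ere measures are weakly continuous under locally uniform convergence~\cite{BT}. So for any continuous function $\chi$ with compact support in the smooth locus of $M$,
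\begin{equation}\label{eq:continuity}
F\mapsto\int_M\chi\,\big(dd^c(-1/F)\big)^k\quad\text{and}\quad F\mapsto\int_M\chi\,(dd^c\log F)^k\quad\text{are continuous on $\Ff$.}
\end{equation}

\section{The inequality}\label{section:inequality}

In this section $p$ is a real number with $\delta/2<p\le k+1$, and all constants are independent of $p$. By \eqref{eq:distance}, the Poincar\'e series
\[
P(p)=\sum_{\gamma\in\Gamma}e^{-pb(\gamma X_0)}
\]
converges. By Lemma~\ref{lemma:height}(3), $\Gamma$ has a fundamental domain in $M$ of finite volume on which $\dT(X_0,X)\le C\log y(X)+C$. As $b$ is Lipschitz, on this domain $e^{-pb(\gamma X)}\le Cy(X)^Ce^{-pb(\gamma X_0)}$. Summing over $\gamma$, we obtain for every measurable $\psi\ge0$
\begin{equation}\label{eq:crude}
\int_M\psi(y)\,e^{-pb}\,\omega^k\le C\,P(p)\,\sup_{t\ge1}\big(t^C\psi(t)\big).
\end{equation}

We will integrate by parts as follows. If $\Phi$ is a smooth $(2k-1)$-form on $\Tgn$ such that $|\Phi|$ and $|d\Phi|$ are integrable on $(M,\omega^k)$, then $\int_Md\Phi=0$. Indeed, $b$ is proper with bounded gradient, so one can cut off with a function of $b-R$ and let $R\to\infty$. In each use below, the integrability comes from \eqref{eq:crude}.

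The polynomial loss in \eqref{eq:crude} means that the part of $M$ lying in the cusps could carry far more mass than the rest. The next lemma is what allows us to control it. It says that on average $\alpha^{k-1}$ has a definite component in the direction normal to the boundary, although $\alpha$ has no uniform pointwise lower bound. The proof adapts Gromov's use of a bounded primitive~\cite{Gromov}. Put
\[
\theta=y^{-2}\,dy\wedge d^cy,\qquad\text{so that}\qquad 0\le\theta\le C\omega.
\]

\begin{lemma}[\textbf{Hardy inequality}]\label{lemma:hardy}
There is $y_0$ such that for every continuous function $\psi\ge0$,
\[
\int_{M\cap\{y>y_0\}}\psi(y)\,e^{-pb}\,\omega^k\le C\int_{M\cap\{y>y_0\}}\psi(y)\,e^{-pb}\,\theta\wedge\alpha^{k-1}.
\]
The constants $y_0$ and $C$ do not depend on $\psi$ or $p$.
\end{lemma}

\begin{proof}
By monotone convergence we may assume that $\psi$ is smooth with compact support in $(y_0,\infty)$. Consider the finite integrals
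\[
J=\int_M\psi(y)e^{-pb}\omega^k,\qquad J_j=\int_M\psi(y)e^{-pb}\,\theta\wedge\alpha^j\wedge\omega^{k-1-j}\quad(0\le j\le k-1).
\]
If $y_0$ is large, Lemma~\ref{lemma:height}(2) gives $J\le CJ_0$. This settles the case $k=1$.

Let $0\le j\le k-2$, and let $\Omega=\alpha^j\wedge\omega^{k-2-j}$. This form is closed, positive and bounded. Since $dy\wedge dy=0$, we have
\[
d\big(\psi(y)\theta\big)=-\psi(y)\,y^{-2}\,dy\wedge dd^cy .
\]
No derivative of $\psi$ appears, and by Lemma~\ref{lemma:height}(1) this form has norm at most $C\psi(y)/y_0$. Applying Stokes' theorem to $\psi(y)e^{-pb}\theta\wedge\beta\wedge\Omega$ gives
\[
J_j\le p\,\Big|\int_M\psi(y)e^{-pb}\,db\wedge\beta\wedge\theta\wedge\Omega\Big|+\frac{CJ}{y_0}.
\]
The positive form $\theta\wedge\Omega$ defines a semidefinite hermitian form on the $(1,0)$-covectors of $M$. We apply the Cauchy--Schwarz inequality to it, using $i\partial b\wedge\bar\partial b=\sigma\le\alpha$ and $i\beta^{1,0}\wedge\beta^{0,1}\le C\omega$. The result is
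\[
J_j\le C\sqrt{J_jJ_{j+1}}+\frac{CJ}{y_0},\qquad\text{and hence}\qquad J_j\le CJ_{j+1}+\frac{CJ}{y_0}.
\]
Combining these inequalities, $J\le CJ_{k-1}+CJ/y_0$ with $C$ independent of $y_0$. For $y_0\ge2C$ the last term can be absorbed.
\end{proof}

For $0<a<1$ define the weight
\[
\psi_a(t)=t^{-a}e^{-a^2t}.
\]
It decays fast enough to overcome the loss in \eqref{eq:crude}, and it tends to $1$ as $a\to0$. It satisfies
\begin{equation}\label{eq:weight}
t^2\psi_a''\ge a\,\psi_a,\qquad|\psi_a'|=\Big(\frac at+a^2\Big)\psi_a .
\end{equation}

\begin{proposition}[\textbf{Main estimate}]\label{prop:estimate}
There are $a_0>0$ and $C$ such that, whenever $0<a<a_0$, $p>\delta/2$ and $k-\frac12\le p\le k+a^2$,
\[
\int_M\psi_a(y)\,e^{-pb}\big(\rho^k+(k-p)_+\,\sigma\wedge\alpha^{k-1}\big)\le C\,a\,P(p).
\]
\end{proposition}

\begin{proof}
Write $\psi$ for $\psi_a(y)$. We apply Stokes' theorem to $(\psi\,d^ce^{-pb}-e^{-pb}d^c\psi)\wedge\alpha^{k-1}$. By \eqref{eq:identity} this gives
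\[
p\int_M\psi\,e^{-pb}\big(\rho^k+(k-p)\,\sigma\wedge\alpha^{k-1}\big)=-\int_Me^{-pb}\,dd^c\psi\wedge\alpha^{k-1}.
\]
We have $dd^c\psi=y^2\psi_a''(y)\,\theta+\psi_a'(y)\,dd^cy$. Replacing $k-p$ by $(k-p)_+$ increases the left side by at most $Ca^2\int_M\psi e^{-pb}\omega^k$. So if $I$ denotes the integral in the statement, \eqref{eq:weight} and Lemma~\ref{lemma:height}(1) give
\[
pI\le-a\int_M\psi\,e^{-pb}\,\theta\wedge\alpha^{k-1}+C_1\,a\int_M\Big(\frac1y+a\Big)\psi\,e^{-pb}\omega^k .
\]
By Lemma~\ref{lemma:hardy}, the first term is at most $-c_1a\int_{M\cap\{y>y_0\}}\psi e^{-pb}\omega^k$ for some $c_1>0$. Choose $y_1\ge y_0$ and $a_0<1$ with $C_1(1/y_1+a_0)\le c_1$. Then the region $y>y_1$ makes a nonpositive total contribution, and
\[
pI\le2C_1a\int_{M\cap\{y\le y_1\}}e^{-pb}\omega^k\le C\,a\,P(p)
\]
by \eqref{eq:crude}. Since $p\ge\frac12$, the proposition follows.
\end{proof}

\begin{proof}[Proof of the inequality in Theorem~\ref{theo:main}]
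Suppose that $\delta<2k$. Fix $p$ with $\max(\delta/2,k-\frac12)<p<k$, and let $a\to0$ in Proposition~\ref{prop:estimate}. Both $\rho^k$ and $\sigma\wedge\alpha^{k-1}$ are nonnegative, so both vanish on $M$. Then $\alpha^k=\rho^k+k\sigma\wedge\alpha^{k-1}$ vanishes on $M$, contradicting \eqref{eq:positivity}.
\end{proof}

At the critical value, the same estimate produces Teichm\"uller disks tangent to $M$.

\begin{proposition}\label{prop:tangent}
Suppose that $\delta=2k$. Then there are a nonempty open set $U$ of smooth points of $M$ and a nonzero $\xi\in\MF$, tame on $U$, such that for every $X\in U$ the Teichm\"uller disk of $q_\xi(X)$ is tangent to $M$ at $X$.
\end{proposition}

\begin{proof}
Let $U_0$ be a small ball around $X_0$ in the smooth locus of $M$, with pairwise disjoint $\Gamma$-translates. Fix a nonzero continuous $\chi\ge0$ with compact support in $U_0$. By \eqref{eq:continuity}, the function
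\[
m(F)=\int_M\chi\,\big(dd^c(-1/F)\big)^k
\]
attains a minimum $m_0\ge0$ on $\Ff$. We have $dd^c(-1/E_\gamma)=E_\gamma^{-1}\gamma^*\rho$, and $E_\gamma\ge c$ on $U_0$. So $\int_{\gamma U_0}\rho^k\ge c\,m_0$ for every $\gamma\in\Gamma$.

Take $p=k+a^2>\delta/2$. On $\gamma U_0$ we have $\psi_a(y)e^{-pb}\ge c\,e^{-pb(\gamma X_0)}$, with $c$ independent of $a$ and $\gamma$. Summing over $\gamma$ and applying Proposition~\ref{prop:estimate},
\[
c\,m_0\,P(p)\le C\,a\,P(p).
\]
Since $0<P(p)<\infty$ and $a$ is arbitrarily small, $m_0=0$.

Thus there is $F=\Ext_{\xi_1}+\Ext_{\xi_2}\in\Ff$ with $(dd^c(-1/F))^k=0$ on $\{\chi>0\}$. We may assume that $\xi_1\ne0$. Let $U$ be a nonempty open subset of $\{\chi>0\}$ on which each nonzero $\xi_j$ is tame. On $U$ the form $dd^c(-1/F)$ is smooth and everywhere degenerate. Corollary~\ref{cor:sums} gives the conclusion with $\xi=\xi_1$.
\end{proof}

\section{Rigidity}\label{section:rigidity}

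We now show that the conclusion of Proposition~\ref{prop:tangent} forces $M$ to be a Teichm\"uller submanifold.

\begin{proposition}\label{prop:geodesic}
Let $U$ and $\xi$ be as in Proposition~\ref{prop:tangent}. Then $M$ contains the Teichm\"uller disk through any two of its points. Moreover, the axes of pseudo-Anosov mapping classes which are contained in $M$ have dense union in $M$.
\end{proposition}

\begin{proof}
\emph{Step 1: The disks of $\xi$ lie in $M$.} After shrinking $U$, Lemma~\ref{lemma:tame} shows that $q_\xi(U)$ is a submanifold of $\Ww$ of real dimension $2k$. The matrices $\left(\begin{smallmatrix}*&*\\0&1\end{smallmatrix}\right)\in\GL_2^+(\RR)$ preserve imaginary parts of periods. Their orbits define a smooth foliation of $\Ww$, whose leaves project to open subsets of Teichm\"uller disks. Since $\Ww\to\Tgn$ is an immersion, the hypothesis says that this foliation is tangent to $q_\xi(U)$ at every point of $q_\xi(U)$. So for $X\in U$, an open subset of the disk of $q_\xi(X)$ lies in $M$. As $M$ is a closed analytic set, the whole disk does.

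\medskip\noindent\emph{Step 2: An invariant subvariety of dimension at least $2k$.} In the corresponding stratum over $\Mgn$, the differentials whose Teichm\"uller disks map into $N$ form a closed $\GL_2^+(\RR)$-invariant set. By (A1) it is a finite union of affine invariant submanifolds. Hence an open subset of $q_\xi(U)$ lies in a local sheet $V\otimes\CC$ of one of them, say $\mathcal A$. On $q_\xi(U)$ the imaginary part of the period coordinates is constant, so the real part ranges over a $2k$-dimensional submanifold of $V$. Therefore
\[
\dim_\CC\mathcal A=\dim_\RR V\ge2k .
\]

By (A2), the closure of $\mathcal A$ in the space of all nonzero quadratic differentials is algebraic. Let $\Yy$ be the irreducible component of its preimage over $\Tgn$ which contains the sheet above. The connected group $\GL_2^+(\RR)$ preserves $\Yy$, and in particular so does $\CC^*$. The projection $\PP\Yy\to\Tgn$ is proper and holomorphic. Its image is an irreducible analytic subset of $\pi^{-1}(N)$ containing an open subset of $M$, so it equals $M$. It follows that the disk of every $q\in\Yy$ lies in $M$, and that every fiber $\PP\Yy_X$ with $X\in M$ has dimension at least $k-1$. The claim about axes now follows from (A3).

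\medskip\noindent\emph{Step 3: All tangent directions occur.} Let $X$ be a smooth point of $M$. Sending a differential to the tangent line of its disk defines a continuous injection
\[
\PP\Yy_X\longrightarrow\PP(T_XM)\cong\CC\PP^{k-1}.
\]
The source is a projective variety of dimension at least $k-1$, so its rational cohomology in degree $2k-2$ is nonzero. A proper compact subset of $\CC\PP^{k-1}$ has no \v Cech cohomology in that degree. So the injection is onto, and every Teichm\"uller disk tangent to $M$ at $X$ lies in $M$.

By Teichm\"uller's theorem, the union of these disks is a closed subset of $M$ homeomorphic to $\RR^{2k}$. By invariance of domain it meets the smooth locus of $M$ in an open set. The smooth locus is connected and dense, so the union is all of $M$. Thus $M$ contains the disk through $X$ and any other point of $M$. By continuity the same holds when $X$ is not a smooth point.
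\end{proof}

It remains to see that $M$ is smooth. The argument uses the function
\[
G_X=\log\tanh\dT(X,\cdot),
\]
which is plurisubharmonic on $\Tgn$ by a theorem of Krushkal (\cite{Krushkal}; see also~\cite{Miyachi-Green}). In a chart $z$ centered at $X$ we have $G_X=\log|z|+O(1)$, and at infinity $G_X\sim-2e^{-2\dT(X,\cdot)}$. For Monge--Amp\`ere measures on analytic sets and their Lelong numbers we refer to~\cite[Chapter III]{Demailly}.

\begin{lemma}\label{lemma:mass}
Let $M\subset\Tgn$ be a closed irreducible analytic set of dimension $k\ge1$ which contains the Teichm\"uller disk through any two of its points. Then $M$ is smooth, and
\[
\int_M\big(dd^c(-1/E)\big)^k<\infty.
\]
\end{lemma}

\begin{proof}
Let $X\in M$. Every other point of $M$ lies on a Teichm\"uller disk in $M$ centered at $X$, and $G_X$ restricts to $\log|z|$ on that disk. By the maximum principle on these disks, $G_X$ is a maximal plurisubharmonic function on the smooth locus of $M\setminus\{X\}$. So $(dd^cG_X)^k$ vanishes there~\cite{BT}. Where $G_X$ is finite, this measure does not charge the singular locus. Its total mass is therefore its mass at $X$, which is given by the Lelong number of $M$:
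\begin{equation}\label{eq:multiplicity}
\int_M(dd^cG_X)^k=c_k\,\mult_X(M),
\end{equation}
where $c_k>0$ depends only on $k$.

We now use a standard comparison. Let each of $u,w$ be either $-1/E$ or a function $G_X$, and suppose that $u\ge\lambda w$ outside a compact set, where $\lambda>0$. We claim that
\begin{equation}\label{eq:comparison}
\int_M(dd^cu)^k\le\lambda^k\int_M(dd^cw)^k .
\end{equation}
Take $\lambda'>\lambda$ and a large closed ball $K$. For small $\varepsilon>0$ we have $u-\varepsilon>\lambda'w$ near $\partial K$. So the function equal to $u-\varepsilon$ on $K$, and to $\max(u-\varepsilon,\lambda'w)$ elsewhere, is plurisubharmonic. It equals $\lambda'w$ near infinity, because $u<0$ and $w\to0$. By Stokes' theorem it has the same total mass as $\lambda'w$. Letting $K$ grow and $\lambda'\to\lambda$ gives \eqref{eq:comparison}.

Apply this with $u=G_X$, $w=G_{X'}$ and any $\lambda>e^{2\dT(X,X')}$, where $X'$ is a smooth point of $M$ close to $X$. By \eqref{eq:multiplicity} we get $\mult_X(M)<2$, so $M$ is smooth at $X$. By \eqref{eq:distance}, we may also apply it with $u=-1/E$, $w=G_X$ and $\lambda$ large. This gives the second claim.
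\end{proof}

Propositions~\ref{prop:tangent} and~\ref{prop:geodesic} and Lemma~\ref{lemma:mass} together show that if $\delta(\Gamma_M)=2k$, then $N$ is a Teichm\"uller subvariety.

\section{Teichm\"uller submanifolds have minimal growth}\label{section:converse}

The following proposition completes the proof of Theorem~\ref{theo:main}. In it, $M$ need not cover a subvariety.

\begin{proposition}\label{prop:upper}
Let $M\subset\Tgn$ be a Teichm\"uller submanifold of dimension $k\ge1$, and let $X_0\in M$. Then
\[
\#\{\gamma\in\Gamma_M:\dT(X_0,\gamma X_0)\le R\}\le Ce^{2kR}.
\]
In particular, $\delta(\Gamma_M)\le2k$.
\end{proposition}

\begin{proof}
Put $v=-1/E=-e^{-b}$, so that $d^cv=e^{-b}d^cb$ and $dd^cv=e^{-b}(\alpha-\sigma)$. The form $\sigma$ vanishes on the level sets of $b$. For a regular value $T$ of $b|_M$, two applications of Stokes' theorem give
\[
\int_{M\cap\{b<T\}}(dd^cv)^k=e^{-kT}\int_{M\cap\{b=T\}}d^cb\wedge\alpha^{k-1}=e^{-kT}\int_{M\cap\{b<T\}}\alpha^k .
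\]
By Lemma~\ref{lemma:mass}, it follows that $\int_{M\cap\{b<T\}}\alpha^k\le Ce^{kT}$ for all $T$.

Let $U_0\subset M$ be a small ball around $X_0$, and let $0\le\chi\le1$ be a nonzero continuous function with compact support in $U_0$. For each $F\in\Ff$, Corollary~\ref{cor:sums} shows that $dd^c\log F$ is smooth and strictly positive on some nonempty open subset of $\{\chi>0\}$. So $\int_M\chi(dd^c\log F)^k>0$. By \eqref{eq:continuity} and the compactness of $\Ff$,
\[
\int_{\gamma U_0}\alpha^k\ge\int_M\chi\,(dd^c\log E_\gamma)^k\ge c\qquad\text{for all }\gamma\in\Gamma_M .
\]
The sets $\gamma U_0$ have bounded overlap. By \eqref{eq:distance}, those with $\dT(X_0,\gamma X_0)\le R$ lie in $\{b<2R+C\}$. The proposition follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:families}]
Let $N$ be the closure of $\phi(B)$. The lift of $\phi$ to the universal cover of $B$ maps into a unique lift $M$ of $N$, so $G<\Gamma_M$. After passing to a finite cover of $B$, the map $\phi$ lifts to a dominant morphism to the normalization $\hat N$ of $M/\Gamma$, with $\Gamma$ as in Section~\ref{section:prelim}. Under a dominant morphism of normal varieties, the image of the fundamental group has finite index~\cite[Proposition 2.10]{Kollar}. The map $\pi_1(\hat N)\to\Gamma$ is onto because $M$ is irreducible. So $G$ has finite index in $\Gamma_M$, and Theorem~\ref{theo:main} applies.
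\end{proof}

Corollary~\ref{cor:covering} is immediate from Theorem~\ref{theo:main} and~\cite[Theorem 1.1]{Jia}, since covering constructions are Teichm\"uller submanifolds~\cite{BS}.

\begin{proof}[Proof of Corollary~\ref{cor:rigidity}]
Let $G$ be the monodromy group. Let $M'$ be the lift of the closure of $\phi(B)$ found in the previous proof, so that $G$ has finite index in $\Gamma_{M'}$. By Corollary~\ref{cor:families} and Proposition~\ref{prop:upper},
\[
2\dim M'\le\delta(G)\le\delta(\Gamma_M)\le2k .
\]
Suppose that $\dim M'=k$. Then $\delta(\Gamma_{M'})=2k$, so Propositions~\ref{prop:tangent} and~\ref{prop:geodesic} apply to $M'$. It is therefore enough to show that every pseudo-Anosov axis contained in $M'$ is contained in $M$. This gives $M'\subset M$, and hence $M'=M$.

Let $f\in\PMod(\Sgn)$ be pseudo-Anosov with axis in $M'$. It permutes the finitely many translates of $M'$ which contain its axis. After replacing $f$ by a power we may thus assume that $f\in G$, so that $f$ preserves $M$. We follow an argument of Bers~\cite{Bers}. The sublevel sets of $X\mapsto\dT(X,fX)$ are compact modulo $\langle f\rangle$, so this function has a minimum on $M$, say at $X$. The midpoint $Y$ of the segment $[X,fX]$ lies in $M$, and
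\[
\dT(Y,fY)\le\dT(Y,fX)+\dT(fX,fY)=\dT(X,fX).
\]
By minimality this is an equality, so the segments $[f^jX,f^{j+1}X]$ join up to form an $f$-invariant geodesic in $M$. This geodesic is the axis of $f$.
\end{proof}

\begin{remark}[\textbf{Local rigidity}]\label{rmk:local}
Consider a deformation, in the sense of~\cite[Section 5]{Servan}, of the normalization map of a Teichm\"uller subvariety $N$. Its members are proper immersions of quasi-projective varieties of dimension $\dim N$, with monodromy in $\Gamma_M$. They are algebraic by the big Picard theorem for moduli space, so by Corollary~\ref{cor:rigidity} they all have image $N$. This is the only point at which the proof of triviality in~\cite[Section 5]{Servan} uses the Weil--Petersson hypothesis; the rest needs only that $M$ is smooth. So every Teichm\"uller subvariety, and in particular every covering construction, is locally rigid.
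\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:growth}]
Every nonzero quadratic differential has a cylinder in some direction~\cite{Masur-cyl}, so the image of a Teichm\"uller disk is never relatively compact in $\Mgn$. A complete subvariety of positive dimension is therefore not Teichm\"uller, and (1) follows from Theorem~\ref{theo:main}.

The pure surface braid group is the monodromy group of the family over the configuration space of $n$ points on any fixed Riemann surface of genus $g$. So its critical exponent is at least $2n$. If it were equal to $2n$, every fiber of $\Mgn\to\mathcal M_g$ would be a Teichm\"uller subvariety, and by Corollary~\ref{cor:rigidity} all these fibers would coincide. This is absurd, and (2) follows.
\end{proof}

\begin{thebibliography}{EMMW20}

\bibitem[AW]{AW} F.~Arana-Herrera and A.~Wright, \emph{The geometry of totally geodesic subvarieties of moduli spaces of Riemann surfaces}, preprint.

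\bibitem[ABEM12]{ABEM} J.~Athreya, A.~Bufetov, A.~Eskin and M.~Mirzakhani, \emph{Lattice point asymptotics and volume growth on Teichm\"uller space}, Duke Math. J. \textbf{161} (2012).

\bibitem[BT82]{BT} E.~Bedford and B.~A. Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. \textbf{149} (1982).

\bibitem[BS]{BS} F.~Benirschke and C.~A. Serv\'an, \emph{Isometric embeddings of Teichm\"uller spaces are covering constructions}, arXiv:2305.04153.

\bibitem[Ber78]{Bers} L.~Bers, \emph{An extremal problem for quasiconformal mappings and a theorem by Thurston}, Acta Math. \textbf{141} (1978).

\bibitem[BCG95]{BCG} G.~Besson, G.~Courtois and S.~Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. \textbf{5} (1995).

\bibitem[Bow79]{Bowen} R.~Bowen, \emph{Hausdorff dimension of quasi-circles}, Publ. Math. IH\'ES \textbf{50} (1979).

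\bibitem[CMW]{CMW} C.~Connell, D.~B. McReynolds and S.~Wang, \emph{The natural flow and the critical exponent}, preprint (2023).

\bibitem[Dem]{Demailly} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book.

\bibitem[DK20]{DK} S.~Dey and M.~Kapovich, \emph{A note on complex-hyperbolic Kleinian groups}, Arnold Math. J. \textbf{6} (2020).

\bibitem[EMMW20]{EMMW} A.~Eskin, C.~T. McMullen, R.~E. Mukamel and A.~Wright, \emph{Billiards, quadrilaterals and moduli spaces}, J. Amer. Math. Soc. \textbf{33} (2020).

\bibitem[EMM15]{EMM} A.~Eskin, M.~Mirzakhani and A.~Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $\mathrm{SL}(2,\RR)$ action on moduli space}, Ann. of Math. \textbf{182} (2015).

\bibitem[Fil16]{Filip} S.~Filip, \emph{Splitting mixed Hodge structures over affine invariant manifolds}, Ann. of Math. \textbf{183} (2016).

\bibitem[Gar84]{Gardiner} F.~P. Gardiner, \emph{Measured foliations and the minimal norm property for quadratic differentials}, Acta Math. \textbf{152} (1984).

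\bibitem[Gro91]{Gromov} M.~Gromov, \emph{K\"ahler hyperbolicity and $L_2$-Hodge theory}, J. Differential Geom. \textbf{33} (1991).

\bibitem[HZ]{HZ} T.~Hu and K.~Zuo, \emph{Finiteness of algebraic Weil--Petersson totally geodesic curves in pointed moduli spaces}, arXiv:2610.35086.

\bibitem[HM79]{HM} J.~Hubbard and H.~Masur, \emph{Quadratic differentials and foliations}, Acta Math. \textbf{142} (1979).

\bibitem[Jia]{Jia} L.~Jia, \emph{Totally geodesic submanifolds of Teichm\"uller space in complex dimension at least three}, arXiv:2609.15602.

\bibitem[Ker80]{Kerckhoff} S.~P. Kerckhoff, \emph{The asymptotic geometry of Teichm\"uller space}, Topology \textbf{19} (1980).

\bibitem[Kol95]{Kollar} J.~Koll\'ar, \emph{Shafarevich maps and automorphic forms}, Princeton University Press, 1995.

\bibitem[Kru92]{Krushkal} S.~L. Krushkal, \emph{The Green function of Teichm\"uller spaces with applications}, Bull. Amer. Math. Soc. \textbf{27} (1992).

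\bibitem[LSY04]{LSY} K.~Liu, X.~Sun and S.-T. Yau, \emph{Canonical metrics on the moduli space of Riemann surfaces I}, J. Differential Geom. \textbf{68} (2004).

\bibitem[LS17]{LS} L.~Liu and W.~Su, \emph{Variation of extremal length functions on Teichm\"uller space}, Int. Math. Res. Not. (2017).

\bibitem[Mas76]{Masur-WP} H.~Masur, \emph{The extension of the Weil--Petersson metric to the boundary of Teichm\"uller space}, Duke Math. J. \textbf{43} (1976).

\bibitem[Mas86]{Masur-cyl} H.~Masur, \emph{Closed trajectories for quadratic differentials with an application to billiards}, Duke Math. J. \textbf{53} (1986).

\bibitem[McM00]{McM-Kahler} C.~T. McMullen, \emph{The moduli space of Riemann surfaces is K\"ahler hyperbolic}, Ann. of Math. \textbf{151} (2000).

\bibitem[McM09]{McM-rigid} C.~T. McMullen, \emph{Rigidity of Teichm\"uller curves}, Math. Res. Lett. \textbf{16} (2009).

\bibitem[MMW17]{MMW} C.~T. McMullen, R.~E. Mukamel and A.~Wright, \emph{Cubic curves and totally geodesic subvarieties of moduli space}, Ann. of Math. \textbf{185} (2017).

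\bibitem[Min93]{Minsky} Y.~N. Minsky, \emph{Teichm\"uller geodesics and ends of hyperbolic $3$-manifolds}, Topology \textbf{32} (1993).

\bibitem[Miy17]{Miyachi-ext} H.~Miyachi, \emph{Extremal length functions are log-plurisubharmonic}, Contemp. Math. \textbf{696} (2017).

\bibitem[Miy19]{Miyachi-Green} H.~Miyachi, \emph{Pluripotential theory on Teichm\"uller space I: Pluricomplex Green function}, Conform. Geom. Dyn. \textbf{23} (2019).

\bibitem[M\"ol06]{Moller} M.~M\"oller, \emph{Variations of Hodge structures of a Teichm\"uller curve}, J. Amer. Math. Soc. \textbf{19} (2006).

\bibitem[Roy71]{Royden} H.~L. Royden, \emph{Automorphisms and isometries of Teichm\"uller space}, Ann. of Math. Studies \textbf{66} (1971).

\bibitem[Ser]{Servan} C.~A. Serv\'an, \emph{Local rigidity of covering constructions and Weil--Petersson subvarieties of the moduli space of curves}, arXiv:2509.25523.

\bibitem[Wri14]{Wright-field} A.~Wright, \emph{The field of definition of affine invariant submanifolds of the moduli space of abelian differentials}, Geom. Topol. \textbf{18} (2014).

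\bibitem[Wri20]{Wright-TG} A.~Wright, \emph{Totally geodesic submanifolds of Teichm\"uller space}, J. Differential Geom. \textbf{115} (2020).

\end{thebibliography}
\end{document}
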